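\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\room}{room}

\title{Subfields and a tight Szemer\'edi--Trotter theorem over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yu recently found the order of the largest number of incidences between $m$ points and $n$ lines over an algebraically closed field, and asked for a tight bound over $\FF_{p^\alpha}$.
We give such a bound, with a constant depending only on $\alpha$.
More generally, over any field $\FF$ of characteristic $p>0$, we bound the number of incidences by
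\[O_\eps\left(m+n+(mn)^{2/3+\eps}+\max\min\left\{r^bm,\ r^an,\ \frac{mn}{r^{a+b-1}}\right\}\right),\]
where the maximum is over subfields $\FF_r\subseteq\FF$ and $a,b\geq1$ with $a+b-1\leq[\FF:\FF_r]$.
This is tight apart from the $\eps$ in the exponent, which can be removed when $p\geq(mn)^\eps$.
For fields such as $\FF_r(t)$ we also prove the bound $O(m+n+r^{1/3}(mn)^{2/3})$ with an absolute constant.
\end{abstract}
\maketitle

\section{Introduction}
Let $\cP$ be a set of $m$ points and $\cL$ a set of $n$ lines in the plane over a field $\FF$, and write $I(\cP,\cL)$ for the number of incident pairs.
Szemer\'edi and Trotter \cite{ST83} proved that $I(\cP,\cL)\lesssim m+n+(mn)^{2/3}$ over the reals.
The first nontrivial bound over prime fields is due to Bourgain, Katz and Tao \cite{BKT04}.
Recently, Lewko \cite{Lew26} and independently Miao and Xie \cite{MX26} showed that in characteristic $p$ it suffices to add the term $mn/p$.
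Yu then sharpened this as follows.

\begin{theorem}[Yu \cite{Yu26}]\label{thm:yu}
Suppose that $\FF$ has characteristic $p>0$, that $m\leq n$, and that $p^{2(k-1)}\leq n<p^{2k}$. Then
\[I(\cP,\cL)\lesssim p^{k-1}m+n+(mn)^{2/3}+\frac{mn}{p^k}.\]
\end{theorem}

This is tight over algebraically closed fields, where the subfields $\FF_{p^{k-1}}$ and $\FF_{p^k}$ supply the examples.
The bound does not improve when those subfields are missing: for $p=2$ and $m=n$ it is of order $n^{3/2}$ over every field.
Yu \cite[Section 6.1]{Yu26} asked for a tight bound over $\FF_{p^\alpha}$ with $\alpha\geq3$.

We prove a bound that takes the subfields of $\FF$ into account.
For the rest of the paper, $\FF$ has characteristic $p>0$. Set
\[\Lambda_\FF(m,n)=\max_{r,a,b}\ \min\left\{r^bm,\ r^an,\ \frac{mn}{r^{a+b-1}}\right\},\]
where $\FF_r$ ranges over the finite subfields of $\FF$, and $a,b$ over the positive integers with $a+b-1\leq[\FF:\FF_r]$.

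\begin{theorem}[Szemer\'edi--Trotter with subfields]\label{thm:main}
For every $0<\eps<1$,
\[I(\cP,\cL)\lesssim_\eps m+n+(mn)^{2/3+\eps}+\Lambda_\FF(m,n).\]
If $p\geq(mn)^\eps$, then
\[I(\cP,\cL)\lesssim_\eps m+n+(mn)^{2/3}+\Lambda_\FF(m,n).\]
\end{theorem}

All four terms are needed.

\begin{proposition}\label{prop:tight}
Suppose that $m,n\leq|\FF|^2$, $m\leq|\FF|n$ and $n\leq|\FF|m$.
Then some set of at most $m$ points and at most $n$ lines in $\FF^2$ has $\gtrsim m+n+(mn)^{2/3}+\Lambda_\FF(m,n)$ incidences.
\end{proposition}

If one of the last two conditions fails, the trivial bound $O(|\FF|\min(m,n))$ is attained.
Over $\FF_{p^\alpha}$ we always have $mn\leq p^{5\alpha}$.
Hence the second part of Theorem \ref{thm:main} is tight in every regime up to a constant depending only on $\alpha$, which answers Yu's question for each fixed $\alpha$.

We have not been able to remove the $\eps$ for all fields of small characteristic.
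We can avoid it when $\FF$ has a suitable valuation, as $\FF_r(t)$ and $\FF_r((t))$ do.

\begin{theorem}\label{thm:valued}
If $\FF$ has a valuation whose residue field has $r<\infty$ elements, then
\[I(\cP,\cL)\lesssim m+n+r^{1/3}(mn)^{2/3}.\]
\end{theorem}

The plane $\FF_r^2$ shows that the factor $r^{1/3}$ cannot be improved.

\subsection{Comparison with known bounds}
A minimum of three numbers is at most their geometric mean.
Therefore, if the largest proper subfield of $\FF_q$ has $r$ elements, Theorem \ref{thm:main} gives
\begin{equation}\label{eq:simple}
I(\cP,\cL)\lesssim_\eps m+n+(mn)^{2/3+\eps}+r^{1/3}(mn)^{2/3}+\frac{mn}{q}.
\end{equation}
For $q=2^\alpha$ with $\alpha$ prime and $m=n\leq q^{3/2}$, this is $O_\eps(n^{4/3+2\eps})$.
Previously there was Vinh's bound $mn/q+\sqrt{qmn}$ \cite{Vin11}, which is trivial for $m=n\leq q$, together with small power savings over $n^{3/2}$ for sets that avoid subfields \cite{Jon11,Moh20}.
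For an example in large characteristic, take $q=p^3$ and $m=n=p^4$.
Theorem \ref{thm:yu} gives $p^6$ and Vinh's bound gives $p^{11/2}$, while the correct order is $p^{16/3}$.

Bays and Martin \cite{BM23} proved a power saving in the setting of Theorem \ref{thm:valued}.
The best previous bound that we know of there is Tartarotti's $O_r(m+n+m^{8/9}n^{5/9})$ \cite{Tar26}.

\subsection{Ideas of the proofs}
The Frobenius map $z\mapsto z^Q$, where $Q$ is a power of $p$, produces a second copy of the configuration.
We interpolate a polynomial relation between the points of the second copy and the lines of the first.
Differentiating it shows that the slopes through a point are roots of a lacunary polynomial, and a valuation bounds the number of such roots.
Lacunary polynomials in finite geometry go back to R\'edei \cite{Red73}, and comparing tangent lines with Frobenius images is in the spirit of St\"ohr and Voloch \cite{SV86}.

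Without a valuation, we split the exponents of the relation into digits and show that the resulting equations have degree one in each digit.
Their linearizations define two large $\FF_p$-subspaces of $\FF$ whose products span a small space.
The subfield then comes from the linear version of Kneser's theorem due to Hou, Leung and Xiang \cite{HLX02}.
One of our relations is built with the methods of \cite{Lew26,MX26,Yu26}.

\subsection{Structure of the paper}
Section \ref{sec:valued} proves Theorem \ref{thm:valued}.
We construct the relations in Section \ref{sec:relations}, study them in Section \ref{sec:structure}, and deduce Theorem \ref{thm:main} in Section \ref{sec:subfield}.
Section \ref{sec:tight} proves Proposition \ref{prop:tight}, and Section \ref{sec:conclude} contains some remarks.

\section{Fields with a valuation}\label{sec:valued}
Vertical lines account for at most $m$ incidences, so we discard them in all upper bounds.
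We write points as $w=(x,y)$ and lines as $y=sx+t$.

We will use the following observation.
Suppose that in a nonempty configuration every point is on at least $R\geq2$ lines and every line has at least $R'\geq2$ points. Then
\begin{equation}\label{eq:kst}
\text{there are at least $R'^2/2$ points and at least $R^2/2$ lines.}
\end{equation}
Indeed, there are more than $R'$ lines, and the $i$-th of them has at least $R'-i+1$ points that are on no earlier line. The second bound is dual.

\subsection{Lacunary polynomials}
The valuation is used only in the next lemma.

\begin{lemma}\label{lem:lacunary}
Let $\FF$ be as in Theorem \ref{thm:valued}, and let $Q$ be a power of $p$ with $Q>e\geq1$.
If $A,B\in\FF[S]$ have degree at most $e$ and are not both zero, then $f=A+S^QB$ has at most $2re$ roots in $\FF$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the set of roots, and assume $|\Sigma|\geq2$.
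Consider the closed balls whose center is in $\Sigma$ and whose radius is a distance between two roots.
Choose a smallest one that contains more than half of $\Sigma$.
Affine substitutions preserve the form of $f$, so we may assume that this ball is the valuation ring $\mathcal O$.
By minimality, each residue class contains at most half of $\Sigma$.

Scale $f$ so that its coefficients are in $\mathcal O$ and its reduction $\bar f$ is nonzero.
The number of roots in a residue class $c$ is at most the multiplicity of $c$ as a root of
\[\bar f=(\bar A+c^Q\bar B)+(S-c)^Q\bar B.\]
This multiplicity is at most $e$ unless $\bar A+c^Q\bar B=0$, which happens for at most one $c$.
If it never happens, then $|\Sigma|/2<re$.
If it does, then $\bar B\neq0$, so at most $\deg f-\deg\bar f\leq e$ roots lie outside $\mathcal O$.
In that case $|\Sigma|\leq|\Sigma|/2+(r-1)e+e$.
\end{proof}

\subsection{Finishing the proof}
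\begin{proof}[Proof of Theorem \ref{thm:valued}]
Let $I=I(\cP,\cL)$, $R=I/3m$ and $R'=I/3n$. We may assume that $R$ and $R'$ exceed a large absolute constant.
Repeatedly delete points on fewer than $R$ lines and lines with fewer than $R'$ points.
A nonempty configuration remains, say with $m'$ points.
Set $k=\lceil R'\rceil-1$ and $e=\lceil4m'/k^2\rceil$.
Then $e<m'$, and $e\lesssim m/R'^2$ by \eqref{eq:kst}.

Consider pairs $(Q,G)$, where $Q>e$ is a power of $p$ and $G\in\FF[X,Y,S,T]$ is nonzero, has degree at most $k$ in $(X,Y)$ and at most $e$ in $(S,T)$, and satisfies
\[G(x^Q,y^Q,S,y-xS)=0\quad\text{in $\FF[S]$ for every remaining point $(x,y)$.}\]
Such pairs exist because $\binom{k+2}2\binom{e+2}2>m'(e+1)$.
Choose one with the least degree in $(X,Y)$.
This degree is positive, since otherwise $G$ would have $m'$ distinct factors $T+xS-y$.
The derivatives $\partial_XG$ and $\partial_YG$ are not both zero, since otherwise $G=G'(X^p,Y^p,S,T)$ and $(pQ,G')$ would be a better pair.
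By minimality, there is therefore a point $(x,y)$ for which
\[A=(\partial_XG)(x^Q,y^Q,S,y-xS)\quad\text{and}\quad B=(\partial_YG)(x^Q,y^Q,S,y-xS)\]
are not both zero.

For every remaining line, $G(X,s^QX+t^Q,s,t)$ has more than $k$ roots and so is zero.
Differentiating in $X$ gives $A(s)+s^QB(s)=0$ for every line through $(x,y)$.
Lemma \ref{lem:lacunary} now gives $R\leq2re\lesssim rm/R'^2$, that is, $I^3\lesssim rm^2n^2$.
\end{proof}

\section{Twisted relations}\label{sec:relations}
Let $\FF=\FF_q$ with $q=p^\alpha$. For $z\in\FF$ and $\gamma\in\ZZ$, write $z_\gamma=z^{p^\gamma}$, and write $z_J=(z_j)_{j\in J}$ for $J\subseteq\ZZ$. Set
\[I=I(\cP,\cL),\quad N=mn,\quad R=\frac I{6m},\quad R'=\frac I{6n},\quad W=\frac I{6N^{2/3}},\]
so that $RR'^2=W^3m$ and $R^2R'=W^3n$.
Fix $\eps$, and let $\eta=\eps^2/40$.
Until the end of Section \ref{sec:subfield}, implicit constants depend only on $\eps$.
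Our goal is the following statement.

\begin{proposition}\label{prop:goal}
Suppose that $R$, $R'$ and $W$ are sufficiently large in terms of $\eps$, and that either
\[\textup{(I)}\ \ p\geq N^\eta,\qquad\text{or}\qquad\textup{(II)}\ \ p<N^\eta\text{ and }W\geq N^\eps.\]
Then there are a subfield $\FF_r\subseteq\FF_q$ and integers $a,b\geq1$ with
\[R\lesssim r^b,\qquad R'\lesssim r^a,\qquad r^{a+b-1}\lesssim N/I,\qquad r^{a+b-1}\leq q.\]
\end{proposition}

We assume its hypotheses from now on. In particular, $N$ is large.

\subsection{Passing to a core}
We first find a subconfiguration on which functions of low degree obey a Schwartz--Zippel lemma.
The extremal choice is in the style of Koml\'os and Szemer\'edi \cite{KS96}.

Call a nonempty set of $\sigma I$ incident pairs \emph{dense} if each point occurring in it is in at least $(1+\sigma^{1/3})R$ of its pairs, and each line occurring in it is in at least $(1+\sigma^{1/3})R'$ of its pairs.
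Repeatedly deleting points of degree below $2R$ and lines of degree below $2R'$ leaves a dense set.
Let $\cI$ be a smallest dense set, and write $|\cI|=\sigma I$.
We call its elements \emph{flags}, and we forget all other incidences, points and lines.
There remain $m'\leq|\cI|/R=6\sigma m$ points and at most $6\sigma n$ lines. Set
\[k=\sigma^{1/3}R'/W,\qquad e=\sigma^{1/3}R/W.\]
Then $k^2e=\sigma m$. By \eqref{eq:kst}, $k^3\gtrsim R'^2$ and $e^3\gtrsim R^2$, so $k,e\geq1$.

A function on $\cI$ is \emph{tame} if on the flags of each line it is identically zero or has $O(k)$ zeros, and on the flags of each point it is identically zero or has $O(e)$ zeros.

\begin{lemma}\label{lem:sz}
A tame function that is not identically zero vanishes on only $O(|\cI|/W)$ flags.
\end{lemma}
\begin{proof}
Let $\cI'$ be the set of flags where the function is nonzero.
For some $0<u=O(1/W)$, the points of $\cI'$ have degree at least $(1+(1-u)\sigma^{1/3})R$ in $\cI'$, and similarly for lines.
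If $|\cI'|\leq(1-u)^3|\cI|$, then $\cI'$ would be a smaller dense set.
\end{proof}

In particular, a product of $O(1)$ nonzero tame functions is nonzero and tame.

\subsection{Parameter counting}
A \emph{$j$-relation of bidegree $(k_0,e_0)$} is a nonzero $G\in\FF[X,Y,S,T]$ that has degree at most $k_0$ in $(X,Y)$ and at most $e_0$ in $(S,T)$, and satisfies $G(x_j,y_j,s,t)=0$ at every flag.

\begin{lemma}\label{lem:far}
For every integer $j$, there is a $j$-relation of bidegree $(k,100e)$.
\end{lemma}
\begin{proof}
The identities $G(x_j,y_j,S,y-xS)=0$ impose $m'(\lfloor100e\rfloor+1)$ linear conditions.
There are at least $25k^2e(\lfloor100e\rfloor+1)$ unknowns, and $25k^2e>m'$.
\end{proof}

To obtain the inequality $r^{a+b-1}\lesssim N/I$, we need one relation with better degrees.
We use two known facts. Both are linear-algebraic, so they hold over any field.
\begin{itemize}
\item (Miao--Xie \cite{MX26}; see \cite[Lemmas 3.1 and 3.2]{Yu26}.) Given $m'$ points and an integer $l\geq1$, let $e_0=\lceil2m'/l^2\rceil$ and $d=2le_0-1$. There is a nonzero $f(X,Y,S)$, of degree at most $d$ in $(X,Y)$ and at most $e_0$ in $S$, such that $f(X,sX+t,s)=0$ for every line containing at least $l$ of the points.
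\item (Lewko \cite{Lew26}; see \cite[Lemma 4.2]{Yu26}.) If $\deg_Sf\leq e_0$ and $f(X,sX+t,s)=0$ for $l\geq e_0$ lines through $(x,y)$, then $U^{l-e_0}$ divides $f(x+U,y+SU,S)$.
\end{itemize}

\begin{lemma}\label{lem:near}
Let $Q=p^{j_*}$ be the least power of $p$ with $Q\geq R/10$.
There is a $j_*$-relation of bidegree $(k_0,e_0)$, where $1\leq k_0\lesssim k$, $1\leq e_0\lesssim e$ and $k_0Q\lesssim N/I$.
\end{lemma}
\begin{proof}
Take $f$ from the first fact with $l=\lceil R'\rceil$, and make it square-free.
By \eqref{eq:kst}, we have $e_0\lesssim m'/R'^2\lesssim\sigma R/W^3$ and $d\lesssim m'/R'\lesssim\sigma N/I$.
Set $k_0=d/Q$, so that $k_0\lesssim\sigma R'/W^3$. All the upper bounds in the statement then hold.

Let $g(X,S,T)=f(X,SX+T,S)$.
To each irreducible factor of $g$, attach the largest power $Q'\leq Q$ of $p$ such that the factor lies in $\FF[X^{Q'},S,T]$.
Let $g_{Q'}$ be the product of the factors attached to $Q'$.
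We show that $g_Q$ vanishes on many lines, following \cite[Lemma 5.9]{Yu26}.

Fix $Q'<Q$, and work in the $(X,T)$-plane over $\FF(S)$.
Write $g_{Q'}=h(X^{Q'},T)$.
The polynomial $h$ is square-free and each of its factors has nonzero derivative in the first variable, so $g_{Q'}$ and $(\partial_1h)(X^{Q'},T)$ are coprime.
For a point $w=(x,y)$, let $o_{Q'}(w)$ be the order of vanishing of $g_{Q'}$ at $(x,y-Sx)$ in the $X$-direction.
Both polynomials vanish to order at least $o_{Q'}(w)-Q'$ in that direction, so their intersection multiplicity there is at least this large.
B\'ezout's theorem gives
\[\sum_w\max\{o_{Q'}(w)-Q',0\}\leq(\deg_{X,T}g_{Q'})^2.\]
By the second fact, at most $e_0+\sum_{Q'<Q}o_{Q'}(w)$ lines through $w$ satisfy $(g/g_Q)(X,s,t)=0$.
Such lines therefore carry at most
\[(e_0+2Q/p)m'+d^2\leq Rm'/2\leq|\cI|/2\]
flags, where we used $Q/p<R/10$ and $d^2\lesssim Rm'/W^3$.
On all other lines, $g_Q(X,s,t)=0$.

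Using $(Y-SX)^Q=Y^Q-S^QX^Q$, we can write
\[g_Q(X,S,Y-SX)=\sum_{0\leq l<Q}(Y-SX)^lG_l(X^Q,Y^Q,S).\]
The left side divides $f$.
Its terms whose exponents of $(X,Y)$ are congruent to $(l,0)$ modulo $Q$ sum to $(-SX)^lG_l(X^Q,Y^Q,S)$.
Hence $G=\sum_lT^lG_l(X,Y,S)$ has degree at most $k_0$ in $(X,Y)$ and at most $e_0$ in $(S,T)$.
The function $G(x^Q,y^Q,s,t)$ is tame and vanishes on half of the flags, so it vanishes on all of them by Lemma \ref{lem:sz}.

Finally, suppose $k_0<1$. Then $G\in\FF[S,T]$, and since $R>e_0$, it is divisible by $T+xS-y$ for all $m'$ points. This contradicts $e_0<m'$.
\end{proof}

\subsection{Splitting into digits}
Let $M=\lceil\log_pN\rceil$, so that $j_*\leq M$.
Fix $j_0\in\{j_*\}\cup\{M+1,\ldots,M+\alpha\}$.
Take the $j_0$-relation of bidegree $(k_0,e_0)$ from Lemma \ref{lem:near} if $j_0=j_*$, and from Lemma \ref{lem:far} otherwise.

Let $B$ be the least power of $p$ with $B\geq N^\eta$. Thus $B=p$ in case (I), and $B\leq N^{2\eta}$ in case (II).
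Let $H=\lceil1/\eta\rceil+1$, let $C_0$ be a large multiple of $H^2$, and let $C_1$ be large in terms of $C_0$. Set
\[D=B/C_0,\qquad k'=C_1k_0,\qquad e'=C_1e_0,\qquad W'=\min\{R/e',R'/k'\}\gtrsim W.\]

Let $J$ and $K$ be finite sets of integers, whose elements we call \emph{digits}.
Consider a nonzero polynomial $G$ in variables $(X_j,Y_j)_{j\in J}$ and $(S_i,T_i)_{i\in K}$, of degree $d_\gamma\geq1$ in the pair of variables with index $\gamma$.
We evaluate it at a flag by substituting $x_j,y_j,s_i,t_i$. For $i\in K$ define
\[\room(i)=p^i\Big/\sum_{i'\in K,\ i'<i}d_{i'}p^{i'},\]
which is infinite for the least digit, and define the room of $j\in J$ in the same way.
We call $G$ a \emph{digit relation} if it vanishes at every flag and
\begin{enumerate}
\item[(a)] $|J|,|K|\leq H$, and $d_\gamma\leq D$ and $\room(\gamma)\geq C_0/2$ for all digits $\gamma$;
\item[(b)] $K\subseteq[0,\infty)$, $J\subseteq[j_0,\infty)$, $\sum_{i\in K}d_ip^i\leq e'$ and $\sum_{j\in J}d_jp^j\leq k'p^{j_0}$.
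\end{enumerate}
Since $k',e'\leq N$ and $e'<p^{j_0}$, we have $K\subseteq[0,M]$ and $J\subseteq[j_0,j_0+M]$, and $K$ lies below $J$.

\begin{lemma}
A digit relation exists.
\end{lemma}
\begin{proof}
Consider the monomials $\prod_{0\leq l\leq\log_Bk'}(X^{a_l}Y^{b_l})^{B^l}$ with $a_l+b_l\leq\min\{B,k'/B^l\}/C_0$.
They are distinct, they have degree at most $k'$, and there are at least $k'^2/(2C_0^2)^H$ of them.
Take the analogous monomials in $S,T$ with $e'$ in place of $k'$.
The products span a subspace of the polynomials of bidegree $(k',e')$ whose relative dimension is bounded below independently of $C_1$.
The multiples of our $j_0$-relation form a subspace of relative dimension $1-O(1/C_1)$.
The two subspaces therefore share a nonzero element.
In it, replace $X^{B^l},Y^{B^l}$ by the variables with index $j_0+l\log_pB$, and $S^{B^l},T^{B^l}$ by those with index $l\log_pB$.
Omitting unused digits gives a digit relation.
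\end{proof}

Say that a polynomial has \emph{order} $\lambda$ if its degree in each digit $\gamma$ is at most $\lambda d_\gamma$.
By (b), a polynomial of order $O(1)$ defines a tame function.
The point of the room is that there are no carries between digits.

\begin{lemma}\label{lem:carry}
Let $h\in\FF[(S_i)_{i\in K}]$ have order $\lambda$, and suppose that $h(s_K)=0$ for more than $\lambda e'$ values of $s\in\FF$.
\begin{enumerate}
\item[(1)] If $\lambda<C_0/2$, then $h=0$.
\item[(2)] If $\lambda<\room(i)$, then $(\partial_ih)(s_K)=0$ for all $s\in\FF$.
\end{enumerate}
The same holds for polynomials in $(X_j)_{j\in J}$, with $k'$ in place of $e'$.
\end{lemma}
\begin{proof}
Substituting $S_{i}=S^{p^{i}}$ gives a polynomial of degree at most $\lambda e'$, which must be zero.
Under the hypothesis of (1), distinct monomials give distinct powers of $S$, as one sees from the largest digit in which they differ.
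For (2), put $S=s+V$. The digits below $i$ contribute less than $p^i$ to the exponent of $V$, so the coefficient of $V^{p^i}$ is $(\partial_ih)(s_K)$.
For $J$, use $x_{j_0}$ as the variable.
\end{proof}

We will apply part (1) only with $\lambda=O(H^2)$, where the constant is absolute. This determines $C_0$.

\section{The structure of a minimal relation}\label{sec:structure}
For each $j_0$, fix a digit relation $G$ that minimizes $\sum_\gamma d_\gamma$.
In this section we show that $G$ yields equations of bounded degree at each point and on each line.
The duality $(x,y,s,t)\mapsto(s,-t,x,-y)$ exchanges points with lines and $J$ with $K$, so we prove only one of each pair of dual statements.

\subsection{First derivatives}
For a line $\ell$, let $h|_\ell\in\FF[X_J]$ be obtained from $h$ by setting $Y_j=s_jX_j+t_j$, $S_i=s_i$ and $T_i=t_i$.
For a point $w$, let $h|_w\in\FF[S_K]$ be obtained by setting $X_j=x_j$, $Y_j=y_j$ and $T_i=y_i-x_iS_i$.
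Lemma \ref{lem:carry} gives $G|_\ell=0$ and $G|_w=0$. Set
\[\mu_j=\partial_{Y_j}G,\quad\nu_j=-\partial_{X_j}G,\quad\mu_i=\partial_{T_i}G,\quad\nu_i=\partial_{S_i}G\qquad(j\in J,\ i\in K).\]
Differentiating $G|_\ell$ and $G|_w$ shows that $\nu_j=s_j\mu_j$ and $\nu_i=x_i\mu_i$ at every flag.

No $\mu_\gamma$ vanishes at all flags.
Otherwise $\nu_\gamma$ would too, and by minimality both would be zero polynomials.
Then $G$ would be a polynomial in the $p$-th powers of the variables with index $\gamma$.
Moving this digit to $\gamma+1$ and dividing $d_\gamma$ by $p$ would preserve (a) and (b), contrary to minimality.

Call a flag \emph{regular} if all $\mu_\gamma$ are nonzero there. For a regular flag $(w,\ell)$, define the rational functions
\[\varphi_j^w=\nu_j|_w\big/\mu_j|_w,\qquad\psi_i^\ell=\nu_i|_\ell\big/\mu_i|_\ell.\]
Let $\beta_{ij}$ be the value of $(\partial_{X_j}+s_j\partial_{Y_j})(\partial_{S_i}-x_i\partial_{T_i})G$ at the flag. At a regular flag we have
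\begin{equation}\label{eq:basic}
s_j=\varphi_j^w(s_K),\quad x_i=\psi_i^\ell(x_J),\quad\partial_i\varphi_j^w(s_K)=-\frac{\beta_{ij}}{\mu_j},\quad\partial_j\psi_i^\ell(x_J)=\frac{\beta_{ij}}{\mu_i}.
\end{equation}
In particular $K\neq\emptyset$, because the slopes at a point are distinct.

The function $\mu_i\mu_j\beta_{ij}$ is given by a polynomial of order $3$, so it is tame.
Join $i\in K$ to $j\in J$ by an edge if this function is not identically zero.
Let $\Gamma$ be the connected component of the least element of $K$, and put $J_0=\Gamma\cap J$ and $K_0=\Gamma\cap K$.
Call a flag \emph{good} for $G$ if it is regular and $\beta_{ij}\neq0$ for all edges of $\Gamma$.
The good flags are the support of a nonzero tame function.

\subsection{Room in the component}
In small characteristic, we need to know that the digits of $\Gamma$ are far from the digits below them.

\begin{lemma}\label{lem:room}
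In case \textup{(II)}, every $\gamma\in\Gamma$ has $\room(\gamma)\geq N^{\eps/2}$.
\end{lemma}
\begin{proof}
We claim that every edge $ij$ satisfies
\[\room(j)\geq\min\{\room(i),W'\}/(2D+2),\]
and dually.
We may assume that $j$ has a predecessor $j'=j-\delta$ in $J$.
Choose a regular flag $(w,\ell)$ with $\beta_{ij}\neq0$, and let
\[h=\big(\nu_j\mu_{j'}^{p^\delta}-\mu_j\nu_{j'}^{p^\delta}\big)\big|_w.\]
This polynomial has order $1+p^\delta$. It vanishes at all slopes through $w$, since $s_j=s_{j'}^{p^\delta}$.
At our flag, however, $\partial_ih=-\mu_{j'}^{p^\delta}\beta_{ij}\neq0$.
Lemma \ref{lem:carry}(2) thus forces $1+p^\delta\geq\min\{\room(i),W'\}$.
The claim follows because $\room(j)\geq p^\delta/(D+1)$.

The least element of $K$ has infinite room, and $2D+2\leq N^{2\eta}$.
So each digit within graph distance $6/\eps$ of it has room $\gtrsim N^{\eps-12\eta/\eps}=N^{0.7\eps}$, which exceeds $N^{\eps/2}$.
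By (b), at most $2(1+2/\eps)\leq6/\eps$ digits have that much room.
Hence no digit is at distance $\lfloor6/\eps\rfloor$, and we have accounted for all of $\Gamma$.
\end{proof}

\subsection{Degree one in every digit}
The next lemma is what makes our later uses of B\'ezout's theorem cost only a constant.

\begin{lemma}\label{lem:mobius}
Let $i\in K_0$, and let $\ell$ be a line with a regular flag.
Then $\psi_i^\ell$ has degree at most one in each $X_j$, and it does not depend on $X_j$ unless $ij$ is an edge.
The dual statement holds for $\varphi_j^w$ with $j\in J_0$.
\end{lemma}
\begin{proof}
Fix $j\in J$. Let $\omega=3$ in case (I) and $\omega=d_j$ in case (II).
In both cases $\omega+1<\min\{\room(i),W'\}$, by (a) and Lemma \ref{lem:room}.

Let $(w,\ell)$ be regular.
Make the substitution that defines $G|_w$, except that $X_j=x_j+U$ and $Y_j=y_j+ZU$.
Let $c_l(Z,S_K)$ be the coefficient of $U^l$. It has degree at most $l$ in $Z$.
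For every line $\ell'$ through $w$, with slope $s'$, the identity $G|_{\ell'}=0$ gives $c_l(s'_j,s'_K)=0$.
Therefore
\[(\mu_j|_w)^l\,c_l(\varphi_j^w,S_K)\]
is a polynomial of order $l+1$ that vanishes at all slopes through $w$.
For $l\leq\omega$, Lemma \ref{lem:carry}(2) shows that the derivative of $c_l(\varphi_j^w,S_K)$ in $S_i$ vanishes at $s_K$.
By the chain rule, this says that
\[\nu_i|_\ell-x_i\,\mu_i|_\ell+\partial_i\varphi_j^w(s_K)\,(X_j-x_j)\,\mu_j|_\ell\equiv0\pmod{(X_j-x_j)^{\omega+1}},\]
where the variables $X_{j'}$ with $j'\neq j$ are set equal to $x_{j'}$.

Let $\psi=\psi_i^\ell$ and $\rho=\mu_j|_\ell/\mu_i|_\ell$, and display only their $j$-th variable.
Dividing by $\mu_i|_\ell$ and using \eqref{eq:basic}, we get
\begin{equation}\label{eq:key}
\rho(x_j)\big(\psi(X)-\psi(x_j)\big)\equiv\psi'(x_j)(X-x_j)\rho(X)\pmod{(X-x_j)^{\omega+1}}.
\end{equation}
Multiply by $\mu_i|_\ell(x_j)^2\mu_i|_\ell(X)$.
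Both sides become polynomials in $X-x_j$ of degree at most $d_j$, whose coefficients are polynomials of order $3$ in $x_J$ that depend only on $\ell$.
All but $O(k)$ flags of $\ell$ are regular.
By Lemma \ref{lem:carry}(1), \eqref{eq:key} therefore holds with $x_J$ regarded as a tuple of indeterminates.
We now treat $\psi$ and $\rho$ as functions of one variable over the field generated by the others.

In case (II), the congruence \eqref{eq:key} is an equality.
If $\psi'=0$, it shows that $\psi$ is constant.
Otherwise, use it at two independent values $\xi,\xi'$ of $x_j$ and divide.
We find that $(\psi(X)-\psi(\xi))/(\psi(X)-\psi(\xi'))$ is a nonzero constant multiple of $(X-\xi)/(X-\xi')$, so $\psi$ has degree one.

In case (I), the terms of degree two and three in \eqref{eq:key} give
\[\rho\psi''=2\psi'\rho',\qquad\rho\psi'''=3\psi'\rho''.\]
Every rational function below has degree at most $4D<p$, so it is constant if its derivative is zero.
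The first equation gives $\psi'=c\rho^2$ for a constant $c$. If $c=0$, then $\psi$ is constant.
Otherwise the second equation gives $\rho\rho''=2\rho'^2$, that is, $(1/\rho)''=0$.
Then $\psi'=c/(c_1X+c_2)^2$, and $\psi$ has degree one.

Finally, suppose that $ij$ is not an edge.
By \eqref{eq:basic}, the numerator of $\partial_j\psi$ vanishes at all regular flags of $\ell$.
It has order $2$, so it is zero. In both cases, we saw that $\psi$ then does not depend on $X_j$.
\end{proof}

Thus, for $i\in K_0$ and $j\in J_0$, the functions $\psi_i^\ell$ and $\varphi_j^w$ have degree $O(1)$ and involve only digits of $\Gamma$.
Since $\psi_i^\ell$ is not constant, $J_0\neq\emptyset$.
Raising the equations in \eqref{eq:basic} to the power $p^\delta$ gives equations of the same kind for any translate $\Gamma+\delta$.

\section{Finding the subfield}\label{sec:subfield}
We now have a set $\Gamma$ for each $j_0$.
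Let $\kappa$ be the greatest common divisor of $\alpha$ and all differences between two elements of the same $\Gamma$.
We first show that $p^\kappa$ is large, so that only boundedly many twists matter at a time. We then linearize.

\subsection{Counting paths}
A \emph{path} consists of flags $(w_1,\ell)$, $(w_1,\ell_1)$, $(w',\ell_1)$ with $\ell\neq\ell_1$ and $w'\neq w_1$.
Write its ends as $\ell\colon y=sx+t$ and $w'=(x',y')$.
Given the ends, the path is determined by the first coordinate $z$ of $w_1$.
The slope of $\ell_1$ is $s^*=\chi(z)$, where $\chi(Z)=(y'-sZ-t)/(x'-Z)$.
Let $\chi_\gamma$ be $\chi$ with its coefficients raised to the power $p^\gamma$.
If the two outer flags are good, then $z_\Gamma$ solves the system
\begin{equation}\label{eq:path}
Z_i=\psi_i^\ell(Z_{J_0})\quad(i\in K_0),\qquad\chi_j(Z_j)=\varphi_j^{w'}\big((\chi_i(Z_i))_{i\in K_0}\big)\quad(j\in J_0).
\end{equation}
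This system has degree $O(1)$ and depends only on the ends.
Call the path \emph{good} if its outer flags are good and all principal minors of size $|\Gamma|-1$ of the Jacobian of \eqref{eq:path} at $z_\Gamma$ are nonzero.

\begin{lemma}\label{lem:path}
Among the paths with a given good middle flag, all but a fraction $O(1/W)$ are good.
\end{lemma}
\begin{proof}
By tameness, the outer flags are good for all but a fraction $O(1/W)$ of the paths.
Let $u=x'-z$ and $v=s^*-s$. These two numbers parametrize the paths, and $\chi_\gamma'(z_\gamma)=v_\gamma/u_\gamma$.
Multiply column $\gamma$ of the Jacobian by $u_\gamma$.
By \eqref{eq:basic}, the entries in positions $(i,i)$, $(i,j)$, $(j,j)$ and $(j,i)$, for an edge $ij$, become
\[u_i,\qquad-\frac{\beta_{ij}}{\mu_i}(w_1,\ell)\,u_j,\qquad v_j,\qquad\frac{\beta_{ij}}{\mu_j}(w',\ell_1)\,v_i,\]
and all other entries are zero. Moreover,
\[u_i=\psi_i^{\ell_1}(z_J+u_J)-\psi_i^{\ell_1}(z_J),\qquad v_j=\varphi_j^{w_1}(s^*_K)-\varphi_j^{w_1}(s^*_K-v_K).\]
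Hence every entry is a quotient of polynomials of order at most $4$ in $u_J$ and $v_K$, and is regular and zero at the origin.

Regard $u_J$ and $v_K$ as indeterminates, and keep only the linear part of each entry.
Multiply row $i$ by $\mu_iv_i$ and row $j$ by $-\mu_ju_j$, with $\mu$ and $\beta$ now evaluated at the middle flag.
The result is the Laplacian of the graph $\Gamma$ with edge weights $\beta_{ij}v_iu_j$.
By the matrix-tree theorem, each principal minor in question is
\[\sum_{\text{spanning trees}}\ \prod_{ij\text{ in the tree}}\beta_{ij}v_iu_j.\]
This polynomial is nonzero.
Indeed, give the variables real weights so that the monomials $v_iu_j$ have distinct weights.
The spanning tree of least weight is then unique, so its term cannot cancel.

Each minor is thus a nonzero rational function whose numerator has order $O(H^2)$.
Apply Lemma \ref{lem:carry}(1) first to $u$ and then to $v$.
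The minor vanishes on only a fraction $O(k/R'+e/R)=O(1/W)$ of the paths.
\end{proof}

About $W^3$ paths share the same ends, and this prevents the digits from generating a small integer.

\begin{lemma}\label{lem:gcd}
In case \textup{(II)}, we have $p^\kappa>N^\eps$.
\end{lemma}
\begin{proof}
Let $\theta=\eps\log_pN$, and suppose that $\kappa\leq\theta$.
Let $\mathcal G$ be the set of integers congruent modulo $\alpha$ to a difference of two elements of the same $\Gamma$.
Since $j_0$ runs through all residues modulo $\alpha$, every integer is within $M$ of $\mathcal G$.
So the gaps between consecutive elements of $\mathcal G$ are $O(\theta)$, and their greatest common divisor is $\kappa$.

Let $g$ be the largest gap.
The set of residues modulo $g$ of sums of at most $l$ gaps grows strictly with $l$ until it equals $\kappa\ZZ/g\ZZ$.
For $l=\lceil g/\theta\rceil=O(1)$, it either contains $\kappa$ or has two elements at distance at most $\theta$.
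Adding a bounded multiple of $g$, we obtain an integer $1\leq\delta\leq\theta$ that is a sum of $O(1)$ elements of $\mathcal G$.
Hence there are integers $0=\gamma_0,\gamma_1,\ldots,\gamma_L$, with $L=O(1)$ and $\gamma_L\equiv\delta\pmod\alpha$, such that $\gamma_{l-1}$ and $\gamma_l$ are distinct elements of a translate $\Gamma_l$ of one of the sets $\Gamma$.

By Lemmas \ref{lem:sz} and \ref{lem:path}, at least $|\cI|RR'/4$ paths are good for all $L$ relations involved.
There are at most $m|\cI|/R'$ choices of ends, so some $W^3/4$ of these paths have the same ends.

For each $l$, take the translate of \eqref{eq:path} for $\Gamma_l$ and omit the equation indexed by $\gamma_l$.
Use separate variables for different $l$, except that the $l$-th and $(l+1)$-th systems share $Z_{\gamma_l}$.
Add the equation $Z_{\gamma_L}=Z_{\gamma_0}^{p^\delta}$.
We obtain a square system of size $O(1)$, and each of our paths gives a different solution.

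These solutions are nonsingular.
For a vector in the kernel of the Jacobian, the last equation forces the $\gamma_L$-coordinate to vanish.
The nonzero minor for $\Gamma_L$ then forces all coordinates of the $L$-th system to vanish, including that of $\gamma_{L-1}$, and so on down.
B\'ezout's theorem now gives $W^3\lesssim p^\delta\leq N^\eps$, which contradicts $W\geq N^\eps$.
\end{proof}

In both cases, $q_0=p^\kappa$ is therefore at least $N^\eta$. In particular, $q_0$ is large and $M/\kappa=O(1)$.

\subsection{Linearization}
Let $h=\alpha/\kappa$, and write $z^{[l]}=z^{q_0^l}$ for $l\in\ZZ/h\ZZ$.
The next lemma says that if a set is governed by boundedly many twists, then its equations have many solutions after linearization.
When we say that an equation with rational functions holds, we include that its denominators are nonzero.

\begin{lemma}\label{lem:linear}
Let $\Sigma\subseteq\FF_q$ and $E\geq1$, where $|\Sigma|/E$ is sufficiently large.
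Let $c=O(1)$ be a positive integer, and let $\Omega$ be the image of $[-c,c]$ in $\ZZ/h\ZZ$. Assume the following.
\begin{enumerate}
\item[(i)] For each $l\in\ZZ/h\ZZ$, there is a rational function $g_l$ of degree $O(1)$ such that $z^{[l]}=g_l(z^{[\Omega]})$ for all but $O(E)$ elements $z\in\Sigma$.
\item[(ii)] There are nonempty sets $J_1,K_1\subseteq[0,c]$, one lying entirely above the other, and rational functions $\varphi_j$ of degree $O(1)$, such that $z^{[j]}=\varphi_j(z^{[K_1]})$ for all $j\in J_1$ and all but $O(E)$ elements $z\in\Sigma$.
\end{enumerate}
Then for at least $9/10$ of the elements $z\in\Sigma$, the system
\begin{equation}\label{eq:linear}
v^{[j]}=\sum_{i\in K_1}\partial_i\varphi_j(z^{[K_1]})\,v^{[i]}\qquad(j\in J_1)
\end{equation}
has $\gtrsim|\Sigma|$ solutions $v\in\FF_q$.
\end{lemma}
\begin{proof}
For $l\in\Omega$, we may take $g_l$ to be the $l$-th coordinate.
Let $\varphi_j^{[l]}$ be $\varphi_j$ with its coefficients raised to the power $q_0^l$.
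Clear all denominators in the equations
\begin{equation}\label{eq:shift}
g_{j+l}=\varphi_j^{[l]}\big((g_{i+l})_{i\in K_1}\big)\qquad(j\in J_1,\ l\in\ZZ/h\ZZ).
\end{equation}
We obtain polynomials of degree $O(1)$, each vanishing at $z^{[\Omega]}$ for all but $O(E)$ elements $z\in\Sigma$.
They span a space of dimension $O(1)$.
So their common zero set in $\overline\FF_q^{\,\Omega}$ contains all but $O(E)$ of these points, and it has $O(1)$ irreducible components, each of degree $O(1)$.
Consequently, at least $9/10$ of the elements $z$ satisfy the equations in (ii) and lie on a component $V$ containing $\gtrsim|\Sigma|$ of the points. Fix such $z$ and $V$.

We claim that $|\Sigma|\lesssim q_0^{\dim V}$.
If $\dim V<|\Omega|$, then a nonzero polynomial of degree $O(1)$ in $\dim V+1$ consecutive coordinates vanishes on $V$.
Since $q_0$ exceeds its degree, it becomes a nonzero polynomial of degree $O(q_0^{\dim V})$ in a single twist of $z$, and the claim follows.
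If $V$ is the whole space, then \eqref{eq:shift} for $l=0$ is an identity, so $J_1$ and $K_1$ meet modulo $h$.
Then $|\Omega|=h$, and the claim is trivial.

Since $V$ contains many points from $\Sigma$, no denominator of a $g_l$ vanishes identically on $V$.
Thus the $g_l$ restrict to rational functions on $V$.
Each restriction is regular at $z^{[\Omega]}$, with value $z^{[l]}$.
This is clear for $l\in\Omega$, and it follows for all other $l$ by using \eqref{eq:shift} as an upward or downward recurrence.
Here we use that the denominator of $\varphi_j^{[l]}$ takes the value of a twist of a nonzero number.

Now differentiate \eqref{eq:shift} along the tangent space of $V$ at $z^{[\Omega]}$.
We get a space of dimension at least $\dim V$ of vectors $(v_l)\in\overline\FF_q^{\,h}$ satisfying
\[v_{j+l}=\sum_{i\in K_1}\big(\partial_i\varphi_j(z^{[K_1]})\big)^{[l]}v_{i+l}\qquad(j\in J_1,\ l\in\ZZ/h\ZZ).\]
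This is the $\FF_{q_0}$-linear system \eqref{eq:linear} after extension of scalars, under the isomorphism $\FF_q\otimes_{\FF_{q_0}}\overline\FF_q\cong\overline\FF_q^{\,h}$ given by $v\otimes1\mapsto(v^{[l]})_l$.
Hence \eqref{eq:linear} has at least $q_0^{\dim V}$ solutions in $\FF_q$.
\end{proof}

\subsection{Finishing the proof}
We use the theorem of Hou, Leung and Xiang \cite{HLX02} in the following form.
Let $\mathcal A,\mathcal B$ be nonzero $\FF_p$-subspaces of $\FF_q$, let $\mathcal C$ be the $\FF_p$-span of their products, and let $\FF_r$ be the subfield $\{z:z\mathcal C\subseteq\mathcal C\}$.
Then $|\mathcal C|\geq|\mathcal A||\mathcal B|/r$.

\begin{proof}[Proof of Proposition \ref{prop:goal}]
Call a flag \emph{very good} if it is good for the relation with $j_0=j_*$, and also for more than half of the other $\alpha$ relations.
By Lemma \ref{lem:sz} and Markov's inequality, all but $O(|\cI|/W)$ flags are very good.

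Let $w$ be the point of a very good flag, and let $\Sigma$ be the set of slopes at $w$.
We check the hypotheses of Lemma \ref{lem:linear} with $E=e$ and $c=\lceil4M/\kappa\rceil$.
For this purpose, translate each $\Gamma$ so that its least element is $0$.
Then $\Gamma\subseteq\kappa\ZZ$, $K_0\subseteq[0,M]$ and $J_0\subseteq[j_0-M,j_0+M]$.
If one flag at $w$ is good for a relation, then so are all but $O(e)$ of them.
Hence the relation with $j_0=j_*$ gives (ii).

For (i), let $\gamma\in\kappa\ZZ$.
Since more than half of the residues modulo $\alpha$ are available, our flag is good for two relations whose indices satisfy $j_0+j_0'\equiv\gamma\pmod\alpha$.
Pick $j\in J_0$ and $j'\in J_0'$.
A translate of the first relation expresses $s_\gamma$ in terms of the $s_{\gamma-j+i}$ with $i\in K_0$.
Translates of the second express these in terms of the $s_{\gamma-j-j'+i+i'}$ with $i'\in K_0'$.
Modulo $\alpha$, the last indices are multiples of $\kappa$ in $[-4M,4M]$. This gives (i).

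The same argument applies to the first coordinates of the points on the line of a very good flag.
Here we take $E=k$, use the equations $x_0=\psi_0^\ell(x_{J_0})$, and choose $j_0+j_0'\equiv-\gamma$.

The conclusion of Lemma \ref{lem:linear} fails for at most a tenth of the flags at each such point, and likewise on each such line.
So there is a very good flag at which both conclusions hold.
Return to the untranslated set $\Gamma$ for $j_0=j_*$. By \eqref{eq:basic}, the $\FF_p$-spaces
\begin{align*}
\mathcal A&=\Big\{u\in\FF_q:\mu_iu_i=\sum_{j\in J_0}\beta_{ij}u_j\text{ for all }i\in K_0\Big\},\\
\mathcal B&=\Big\{v\in\FF_q:\mu_jv_j=-\sum_{i\in K_0}\beta_{ij}v_i\text{ for all }j\in J_0\Big\}
\end{align*}
at this flag satisfy $|\mathcal A|\gtrsim R'$ and $|\mathcal B|\gtrsim R$.
For $u\in\mathcal A$ and $v\in\mathcal B$, we have
\[\sum_{\gamma\in\Gamma}\mu_\gamma(uv)^{p^\gamma}=\sum_{i,j}\beta_{ij}u_jv_i-\sum_{i,j}\beta_{ij}v_iu_j=0.\]
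The span $\mathcal C$ of the products thus consists of roots of a nonzero additive polynomial.
By (b) and Lemma \ref{lem:near}, its degree is at most $k'Q\lesssim N/I$.

Let $\FF_r$ be the stabilizer of $\mathcal C$, and let $a$ and $b$ be the dimensions of the $\FF_r$-spans of $\mathcal A$ and $\mathcal B$.
Then $R'\lesssim r^a$ and $R\lesssim r^b$.
The products of these two spans still span $\mathcal C$, so the theorem above gives $r^{a+b-1}\leq|\mathcal C|$.
Since $|\mathcal C|\leq q$ and $|\mathcal C|\lesssim N/I$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $\FF$ be finite.
If $I$ exceeds a large multiple of the first three terms in either bound, then Proposition \ref{prop:goal} applies, because $\eta\leq\eps$.
Its conclusion says that $I\lesssim\Lambda_\FF(m,n)$.

In general, let $A\subseteq\FF$ be the ring generated by all coordinates, slopes and intercepts, together with the inverses of their nonzero differences.
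If $A$ is finite, it is a subfield and we are done.
Otherwise, let $\FF_{q_1}$ be the algebraic closure of $\FF_p$ in the fraction field of $A$, and adjoin it to $A$.
Then $A$ is the coordinate ring of a geometrically integral variety over $\FF_{q_1}$.
By the Lang--Weil estimate \cite{LW54}, there is a homomorphism $A\to\FF_{q_1^l}$ for every large prime $l$.
It keeps points and lines distinct and preserves incidences.
Every subfield of $\FF_{q_1^l}$ either lies in $\FF_{q_1}$ or has at least $p^l>mn$ elements.
As $\FF$ is infinite, it follows that $\Lambda_{\FF_{q_1^l}}(m,n)\leq\Lambda_\FF(m,n)+1$, and the finite case applies.
\end{proof}

\section{Tightness of the bound}\label{sec:tight}
The examples are Cartesian products, as in Elekes's construction \cite{Ele02}.
If $AB+C\subseteq C'$, then the points $A\times C'$ and the lines with slope in $B$ and intercept in $C$ have at least $|A||B||C|$ incidences.
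Our last example is a variant of the one in \cite[Section 5.3]{Yu26}, which is credited there to Zakharov and to ChatGPT-6 Astra.

\begin{proof}[Proof of Proposition \ref{prop:tight}]
It suffices to attain each term up to a constant.
We get $m$ incidences by placing the points on at most $n$ parallel lines, and $n$ incidences dually.
If $\FF$ is finite and $m,n\geq|\FF|$, then taking $C=C'=\FF$ gives $\gtrsim mn/|\FF|$ incidences.
So we may ignore any term that is at most $m+n+mn/|\FF|$.

Fix $r,a,b$ as in the definition of $\Lambda_\FF$, and let $c=r^{a+b-1}$. We may assume $m,n\geq c$.
Choose $\theta\in\FF$ of degree at least $a+b-1$ over $\FF_r$, and let $V_l$ be the $\FF_r$-span of $1,\ldots,\theta^{l-1}$. Let
\[u=\max\left\{1,\left\lfloor\min\left\{\frac m{r^ac},\frac n{r^bc}\right\}\right\rfloor\right\}.\]
If $uc>|\FF|$, then $u>1$ and $r^an<mn/|\FF|$, so the term can be ignored.
Otherwise, let $C=C'$ be a union of $u$ cosets of $V_{a+b-1}$.
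Take $A\subseteq V_a$ of size $\min\{r^a,\lfloor m/uc\rfloor\}$ and $B\subseteq V_b$ of size $\min\{r^b,\lfloor n/uc\rfloor\}$.
Then $|A||B||C|\gtrsim\min\{r^bm,r^an,mn/c\}$.

For the term $N^{2/3}$, where $N=mn$, we may assume that $N^{2/3}\geq2\max(m,n)$ and $N^{1/3}\leq|\FF|$.
Now define $V_l$ over $\FF_p$, with $\theta$ a generator of $\FF$ if $\FF$ is finite, and of large or infinite degree otherwise.
For a real number $z=p^lu\leq|\FF|$ with $l\geq0$ and $1\leq u<p$, put
\[E(z)=V_l+\{0,\ldots,\lceil u\rceil-1\}\,\theta^l.\]
Then $z\leq|E(z)|\leq2z$, $|E(z)+E(z)|\leq2|E(z)|$, and $E(z)E(z')\subseteq E(zz')$ whenever $zz'\leq|\FF|$.
Take $z=m/2N^{1/3}$ and $z'=n/2N^{1/3}$, and set $A=E(z)$, $B=E(z')$, $C=E(zz')$ and $C'=C+C$.
This uses at most $m$ points and $n$ lines, and gives at least $N^{2/3}/16$ incidences.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}
\subsection{Sums and products}
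Elekes's argument \cite{Ele97} applies our bounds to the points $(A+A)\times AA$ and the lines $y=b(x-a)$ with $a,b\in A$.
In $\FF_r(t)$, Theorem \ref{thm:valued} gives
\[\max\{|A+A|,|AA|\}\gtrsim r^{-1/4}|A|^{5/4},\]
which improves the exponent $6/5-\eps$ of Bloom and Jones \cite{BJ14}.
In $\FF_q$ with $q=2^\alpha$ and $\alpha$ prime, \eqref{eq:simple} gives the exponent $5/4-\eps$ for all $|A|\leq q^{2/3}$.

\subsection{An absolute constant}
We expect that $I(\cP,\cL)\lesssim m+n+(mn)^{2/3}+\Lambda_\FF(m,n)$ holds over every field with an absolute constant, but we have not proved this.
Our argument needs the number of digits to be bounded, both to construct a digit relation and to apply B\'ezout's theorem.
The simplest open case is to remove the $\eps$ from \eqref{eq:simple} when $q=2^\alpha$ with $\alpha$ prime.

\end{document}
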